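\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks,citecolor=blue,linkcolor=magenta]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dtv}{D_{\mathrm{TV}}}
\newcommand{\nf}[1]{\|#1\|_{\flat}}
\newcommand{\ns}[1]{\|#1\|_{\sharp}}
\newcommand{\op}[1]{\|#1\|_{\mathrm{op}}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

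\title{Talagrand's Convexity Problem with Two Summands:\\ A Polylogarithmic Dilation Suffices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how much convexity one Minkowski sum creates in Gaussian space. Hua, Song and Tudose recently solved Talagrand's convexity problem: if $A\subset\R^n$ has large Gaussian measure, then a constant dilate of $A+A+A$ contains a convex body of large measure. For $A+A$, Talagrand showed that the dilation must grow with $n$, and the only general upper bound we know in the literature is $O(\sqrt n)$. We prove that a polylogarithmic dilation suffices for every set. This is optimal up to the power of the logarithm. The result follows from a coupling theorem: with probability $1-\delta$, any subgaussian vector equals $\mathrm{polylog}(n/\delta)$ times the sum of two standard Gaussian vectors. As an application, for every covariance matrix we describe, up to polylogarithmic factors, the Gaussian means that a coordinate-wise adversary can confuse.
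\end{abstract}

\section{Introduction}\label{sec:intro}

A set of large Gaussian measure need not contain any sizeable convex set. Talagrand \cite{Tal95,Tal10} asked whether adding the set to itself a bounded number of times must produce one; see also \cite[Problem 54]{Gre}. Work on this question has a geometric side and a probabilistic side.

\paragraph{Sums of large sets} Let $\gamma_n$ be the standard Gaussian measure on $\R^n$. Hua, Song and Tudose \cite{HST26} proved that if $A$ is closed and $\gamma_n(A)>5/6$, then $4(A+A+A)$ contains a convex body of measure at least $1/2$. Two summands behave differently. Talagrand \cite[Proposition 2.6]{Tal95} showed that the following quantity is unbounded.

\begin{definition}[Two-summand dilation]
$L_n$ is the infimum of all $L>0$ such that, for every Borel set $A\subset\R^n$ with $\gamma_n(A)\ge2/3$, the set $L(A+A)$ contains a convex body $K$ with $\gamma_n(K)\ge1/2$.
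\end{definition}

\paragraph{Sums of Gaussian vectors} Song \cite{Son26} showed that the convexity problem is equivalent to writing subgaussian vectors as sums of dependent Gaussian vectors.

\begin{definition}[Subgaussian vector]
A random vector $X$ in $\R^n$ is $1$-subgaussian if $\E e^{\langle u,X\rangle}\le e^{|u|^2/2}$ for all $u\in\R^n$. In particular, $\E X=0$ and $\E|X|^2\le n$.
\end{definition}

A small constant multiple of any such vector is a sum of three standard Gaussian vectors \cite{HST26}. Sums of two are known to include some special families, such as centered contractions of a Gaussian vector \cite{Son26}, but not all subgaussian vectors. The known obstructions are periodic, and they fade quickly under dilation. They leave open whether high dimensions hide a much stronger one:
\begin{center}
\emph{Does $L_n$ grow like a power of $n$, or only like a power of $\log n$?}
\end{center}
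The probabilistic version concerns couplings of two Gaussians:
\begin{center}
\emph{Which random vectors are, up to a small error, the difference of two Gaussian vectors?}
\end{center}
We show that $L_n$ is polylogarithmic, and that up to a polylogarithmic scaling the answer to the second question is ``the subgaussian ones''.

\subsection{Our Results}

Throughout, $c$ and $C$ denote positive absolute constants. We first record the bounds given by standard arguments, which are recalled in Appendix~\ref{app:known}.

\begin{fact}[Elementary bounds]\label{fact:known}
For $n\ge9$, we have $c\sqrt{\log n}\le L_n\le4\sqrt n$.
\end{fact}

Our main result replaces the upper bound by a power of the lower bound.

\begin{theorem}[Convexity from two summands]\label{thm:sets}
Let $\eps,\alpha\in(0,1)$, and let $A,B\subset\R^n$ be Borel sets with $\gamma_n(A)+\gamma_n(B)\ge1+\eps$. For $L=\frac{C}{\eps\alpha}\log^{31}(2n/\eps)$, the set $L(A+B)$ contains a symmetric convex body $K$ with $\gamma_n(K)\ge1-\alpha$. In particular, $L_n=(\log n)^{\Theta(1)}$.
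\end{theorem}

It is a consequence of the following coupling theorem.

\begin{theorem}[Two Gaussians]\label{thm:coupling}
Let $\delta\in(0,1/2]$ and $L\ge C\log^{31}(n/\delta)$. Every $1$-subgaussian vector $X$ in $\R^n$ can be coupled with two standard Gaussian vectors $G_1,G_2$ so that
\[
\Pr\big[X=L(G_1+G_2)\big]\ge1-\delta .
\]
\end{theorem}

No symmetry or isotropy is assumed in either theorem. Conversely, $(G_1+G_2)/2$ is $1$-subgaussian under every coupling, by convexity of the exponential. We have not optimized the exponent $31$, and we do not determine the exact power of $\log n$ in $L_n$.

\paragraph{Coordinate-Wise Corruption} With two summands one can prescribe the difference of two Gaussians, and lower bounds in robust estimation need exactly this. Suppose an adversary may replace an $\eta$-fraction of the samples in each coordinate. For a positive definite $\Sigma$, define
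\begin{align*}
\mathcal M_\eta&=\{\theta:\ \text{some coupling of }X\sim\cN(0,\Sigma),\ Y\sim\cN(\theta,\Sigma)\text{ has }\Pr[X_i\ne Y_i]\le\eta\text{ for all }i\},\\
\mathcal S_\eta&=\{\E\Delta:\ \Pr[\Delta_i\ne0]\le\eta\text{ for all }i,\text{ and }\Sigma^{-1/2}(\Delta-\E\Delta)\text{ is $1$-subgaussian}\}.
\end{align*}
Liu, Park, Rekatsinas and Tzamos \cite{LPRT21} showed that, up to constant factors in $\eta$, the set $\mathcal M_\eta$ consists of the mean shifts that the adversary can hide. For general $\Sigma$ and $\eta n<1/2$, they left the optimal Mahalanobis error between $\Omega(\eta\sqrt n)$ and $O(\eta n)$. We obtain a variational description that holds for each $\Sigma$.

\begin{theorem}[Shifts that can be hidden]\label{thm:robust}
For every $\Sigma$ and $\eta\in(0,1/2]$, we have $\mathcal M_\eta\subset2\mathcal S_\eta$ and $\mathcal S_\eta\subset C\log^{31}(n/\eta)\,\mathcal M_{2\eta}$.
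\end{theorem}

So a lower bound no longer requires a coupling. A sparse, subgaussian, unbiased estimate of the shift is enough, and every coupling yields such an estimate.

\subsection{Overview of Techniques}

Given a suitably scaled $X$, we want two nearly Gaussian vectors whose difference is exactly $X$. The first attempt is $Z\pm X/2$ with $Z$ an independent Gaussian. It fails because both vectors inherit the cumulants of $X$, which are easy to detect in high dimension. We repair it by adding the same correction to both.

\paragraph{Reduction to tame vectors} We first write $X$ as a sum of $O(\log(n/\delta))$ martingale increments and a negligible remainder. Each increment is conditionally \emph{tame}: it satisfies a Poincar\'e-type inequality for polynomials. To find the increments, we decompose the law of $X$ into a mixture that maximizes Shannon entropy minus twice the von Neumann entropy of the Gaussian kernel. Second-order optimality makes each component tame. Subgaussianity, used only at this step, shows that the component means carry about half of the second moment at most, so we can recurse on them.

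\paragraph{Matching cumulants} For a tame $w$, we add to $Z\pm w/2$ a correction that is polynomial in $Z$ and affine in a noisy copy of $w$. We choose its coefficients so that both vectors have Gaussian cumulants up to order $k\approx\log(n/\delta)$. The equations for the coefficients are sums over connected tensor networks. We bound these by operator norms of flattenings, which avoids all factors of $n$, and apply Brouwer's theorem.

\paragraph{Handling small variances} The part of the correction that balances the two signs acts through $\Cov w$. We must therefore divide by a matrix that may be very ill-conditioned. Tameness gives bounds on the cumulants of $w$ that already contain one factor of the covariance. This factor survives in every network that has to be divided.

\paragraph{From cumulants to total variation} The corrected vectors are images of a Poincar\'e vector under maps with small Jacobian. Repeated use of the Poincar\'e inequality shows that smooth test functions are close to polynomials of degree at most $k$, on which our vectors agree with the Gaussian. Adding a common Gaussian of variance $O(k)$ then gives total variation error $\sqrt n\,e^{-\Omega(k)}$.

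Appendix~\ref{app:related} describes the earlier ideas on which these steps draw.

\subsection{Preliminaries}

We write $|x|$ for the Euclidean norm, $\|T\|$ for the Hilbert--Schmidt norm of a tensor, $\op{\cdot}$ for the operator norm, and $\|\cdot\|_p$ for the $L^p$ norm of a random variable or tensor. The indices of a tensor are called \emph{legs}. We write $T[S]$ for the contraction of the last legs of $T$ with $S$, and $\xi^j$ for $\xi^{\otimes j}$. Symmetrization is denoted by $\Sym$. The Hermite tensors are defined by $\sum_jH_j(z)[\xi^j]/j!=e^{\langle\xi,z\rangle-|\xi|^2/2}$.

A vector $V$ has Poincar\'e constant at most $P$ if $\Var g(V)\le P\,\E|\nabla g(V)|^2$ for all locally Lipschitz $g$ such that $g$ and $\nabla g$ grow at most polynomially. For independent vectors, the constant of the pair is the larger of the two constants, and the constant of the sum is at most their sum. The constant of $\cN(0,\Sigma)$ is $\op\Sigma$.

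\begin{fact}[Gaussian smoothing]\label{fact:smooth}
Let $G$ be a standard Gaussian vector and $t>0$.
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item If $g$ has polynomial growth and $F(x)=\E g(x+tG)$, then $\E g(x+tG)^2=\sum_{j\ge0}t^{2j}\|\nabla^jF(x)\|^2/j!$.
\item If $G$ is independent of $(U,U')$, then $\dtv(U+tG,U'+tG)\le\E|U-U'|/t$.
\end{enumerate}
\end{fact}

The next fact combines Wick's formula with the moment--cumulant formula.

\begin{fact}[Diagram formula; see, e.g., \cite{PT11}]\label{fact:diagram}
Let $Z$ be standard Gaussian and independent of $(W_1,\dots,W_m)$, where the $W_v$ are centered and have all moments. For $v\le m$, let $V_v$ be either $T_v[H_{i_v}(Z)]$ or $T_v[H_{i_v}(Z)\otimes W_v]$, a scalar. Call the legs of $T_v$ that meet $H_{i_v}$ Hermite legs, and the leg that meets $W_v$ a source leg.

A diagram consists of a perfect matching of the Hermite legs, with no pair inside one $T_v$, and a partition of the source legs into blocks of size at least two. Its value is obtained by contracting matched legs, and contracting each block with the joint cumulant tensor of its vectors $W_v$. Then $\E[V_1\cdots V_m]$ is the sum of the values of all diagrams. The joint cumulant of $V_1,\dots,V_m$ is the sum over the connected diagrams.
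\end{fact}

\begin{fact}[$st$-numbering \cite{LEC67}]\label{fact:st}
Let $st$ be an edge of a $2$-connected graph. The vertices can be ordered with $s$ first and $t$ last so that every other vertex has both an earlier and a later neighbor.
\end{fact}

\section{Warm-up: Reduction to Tame Vectors}\label{sec:tame}

This section reduces the coupling problem to the following class of vectors.

\begin{definition}[Tame vector]\label{def:tame}
A finitely supported random vector $w$ is $s$-tame if, for every $p\ge2$ and every polynomial $F$ of degree at most $p$,
\[
\Var F(w)\le\sum_{j=1}^{p-1}\frac{s^{2j}}{j!}\,\E\|\nabla^jF(w)\|^2 .
\]
\end{definition}

Tameness is invariant under translation, and $tw$ is $ts$-tame for $t>0$. Linear $F$ gives $\Cov w\preceq s^2\Id$. The sum stops at $p-1$, so the constant tensor $\nabla^pF$ does not appear. This is what will handle directions of small variance.

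\begin{lemma}[Tame increments]\label{lem:increments}
Let $X$ be $1$-subgaussian and $k\ge1$ an integer. On an extension of the probability space there are finite $\sigma$-fields $\cF_0\subset\dots\subset\cF_k$ and a decomposition $X=w_1+\dots+w_k+X_{\mathrm{rem}}$ with the following properties. Each $w_i$ is $\cF_i$-measurable, and conditionally on $\cF_{i-1}$ it is centered and $\sqrt{8k}$-tame. Moreover, $\E|X_{\mathrm{rem}}|\le6\sqrt n\,2^{-k/2}$.
\end{lemma}

We obtain the increments by iterating a decomposition that applies to any finitely supported law. Below, $\mathsf I$ denotes mutual information.

\begin{lemma}[Tame mixtures]\label{lem:mixture}
Let $X$ be finitely supported in $\R^n$, and let $s>0$ and $\beta\ge1$. There is a finitely valued random variable $\omega$, coupled with $X$, such that $X$ is $s$-tame conditionally on each value of $\omega$ and
\[
\mathsf I(X;\omega)\le2\beta\,\E|X|^2/s^2+4ne^{-\beta}.
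\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:increments}]
Let $X_0$ be the conditional expectation of $X$ on a finite partition, chosen so that $\E|X-X_0|^2\le n2^{-k}$. For $l=0,\dots,k-1$, apply Lemma~\ref{lem:mixture} to $X_l$ with $\beta=k$ and $s^2=8k$. Draw $\omega_l$ given $X_l$ using fresh randomness, and put $X_{l+1}=\E[X_l\mid\omega_l]$. By Jensen's inequality every $X_l$ is $1$-subgaussian.

If $\mu$ is a $1$-subgaussian law and $\nu$ has mean $m$, the entropy inequality gives $\langle u,m\rangle\le D_{\mathrm{KL}}(\nu\|\mu)+|u|^2/2$ for all $u$. Hence $|m|^2\le2D_{\mathrm{KL}}(\nu\|\mu)$. Averaging over $\omega_l$,
\[
\E|X_{l+1}|^2\le2\,\mathsf I(X_l;\omega_l)\le\tfrac12\E|X_l|^2+8ne^{-k}.
\]
It follows that $\E|X_k|^2\le17n2^{-k}$, so $X_{\mathrm{rem}}=X-X_0+X_k$ satisfies the stated bound.

Now reverse the order. Put $w_i=X_{k-i}-X_{k-i+1}$, let $\cF_{i-1}$ be generated by $\omega_{k-i},\dots,\omega_{k-1}$, and let $\cF_k$ be generated by $\cF_{k-1}$ and $X_0$. Given $\omega_l$, the variables $\omega_{l+1},\dots,\omega_{k-1}$ are independent of $X_l$. So the law of $w_i$ given $\cF_{i-1}$ is the centered version of the law of $X_{k-i}$ given $\omega_{k-i}$. Finally, $X_l$ is a function of $\omega_{l-1}$ for $l\ge1$, which gives measurability.
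\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:mixture}]
By scaling, assume $s=1$. Let $\mu$ be the law of $X$. Define unit vectors in $\ell^2(\mathbb N^n)$ by
\[
\phi(x)=\big(e^{-|x|^2/2}x^\alpha/\sqrt{\alpha!}\big)_{\alpha\in\mathbb N^n},
\qquad\text{so that}\qquad\langle\phi(x),\phi(y)\rangle=e^{-|x-y|^2/2}.
\]
Distinct points give linearly independent vectors, since the Gaussian kernel is strictly positive definite. For a law $\nu$ on the support of $\mu$, set
\[
Q_\nu=\E_{w\sim\nu}\,\phi(w)\phi(w)^\top,\qquad S(\nu)=-\tr Q_\nu\log Q_\nu\ge0,\qquad\Phi(\nu)=\Ent(\nu)-2S(\nu),
\]
where $\Ent$ is Shannon entropy. Choose a finite mixture $\mu=\sum_\omega p_\omega\nu_\omega$, with all $p_\omega>0$, that maximizes $\sum_\omega p_\omega\Phi(\nu_\omega)$. One exists by Carath\'eodory's theorem, because $\Phi$ is continuous on a finite-dimensional simplex.

\emph{The information is small.} Comparison with the trivial mixture gives
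\[
\mathsf I(X;\omega)=\Ent(\mu)-\sum_\omega p_\omega\Ent(\nu_\omega)\le2S(\mu).
\]
The von Neumann entropy $S(\mu)$ is at most the Shannon entropy of the diagonal $\pi_\alpha=\E\,\phi_\alpha(X)^2$. For each $x$, the weights $\phi_\alpha(x)^2$ form a product of Poisson laws with means $x_i^2$, so $\sum_\alpha|\alpha|\pi_\alpha=\E|X|^2$. By Gibbs' inequality,
\[
S(\mu)\le\beta\,\E|X|^2+\log\sum_\alpha e^{-\beta|\alpha|}\le\beta\,\E|X|^2+2ne^{-\beta}.
\]

\emph{Second-order optimality.} Fix a component $\nu$ and let $w\sim\nu$. Let $F$ have degree at most $p$, where $p\ge2$, and assume $\E F(w)=0$. Write $V=\E F(w)^2$. For small $t$ we can split $\nu$ equally into the two laws $(1\pm tF)\nu$, and this cannot increase the objective. So $t\mapsto\Phi((1+tF)\nu)$ has nonpositive second derivative at $0$.

We work in $\mathcal E=\operatorname{span}\{\phi(x):\nu(x)>0\}$, in an eigenbasis of $Q=Q_\nu$, whose eigenvalues $q_a$ are positive. Put $\dot Q=\E\,F(w)\phi(w)\phi(w)^\top$. The second derivative of $\Ent$ is $-V$. That of $S$ is $-\sum_{a,b}\dot Q_{ab}^2\frac{\log q_a-\log q_b}{q_a-q_b}$, where the fraction means $1/q_a$ if $q_a=q_b$. The logarithmic mean is at most the arithmetic mean, so $\sum_{a,b}2\dot Q_{ab}^2/(q_a+q_b)\le V/2$. By Cauchy--Schwarz, every symmetric operator $M$ on $\mathcal E$ satisfies
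\begin{equation}\label{eq:cs}
(\tr\dot QM)^2\le\frac V2\sum_{a,b}\frac{q_a+q_b}2M_{ab}^2=\frac V2\,\E|M\phi(w)|^2 .
\end{equation}

\emph{The choice of $M$.} Consider the symmetric function
\[
f(x,y)=\tfrac12\big(F(x)+F(y)\big)-\tfrac1{2p}\langle\nabla F(x)-\nabla F(y),x-y\rangle .
\]
Define $M$ by $\langle\phi(x),M\phi(y)\rangle=f(x,y)e^{-|x-y|^2/2}$ for $x,y$ in the support of $\nu$. Since $f(x,x)=F(x)$, we have $\tr\dot QM=V$. Taylor expansion gives
\[
f(y+u,y)=\sum_{|\alpha|\le p}c_{|\alpha|}\,\partial^\alpha F(y)\frac{u^\alpha}{\alpha!},
\qquad c_0=1,\quad c_1=\tfrac12,\quad c_j=\tfrac12\big(1-\tfrac jp\big)\ \text{ for }2\le j\le p .
\]
Thus $\langle\phi(x),M\phi(y)\rangle=\langle\phi(x-y),v_y\rangle$, where $v_y=(c_{|\alpha|}\partial^\alpha F(y)/\sqrt{\alpha!})_{|\alpha|\le p}$. The map $\phi(x)\mapsto\phi(x-y)$ preserves inner products, so it extends to a linear isometry on $\mathcal E$. Hence $|M\phi(y)|\le|v_y|$. As $c_p=0$, we obtain
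\[
\E|M\phi(w)|^2\le V+N,\qquad\text{where }N=\sum_{j=1}^{p-1}\E\|\nabla^jF(w)\|^2/j! .
\]
Now \eqref{eq:cs} gives $V^2\le V(V+N)/2$, that is, $V\le N$.
\end{proof}

\section{Core Coupling Construction}\label{sec:core}

In this section $k$ is a multiple of $4$ that exceeds a large absolute constant and satisfies $n\le e^k$. We set
\[
\rho=k^{-12},\qquad\tau=\rho^2,\qquad\sigma=k^{-29},\qquad\lambda=e^{-2k},\qquad R=15\sqrt k .
\]
Then $2k^4\sigma\le\tau$ and $\lambda\le\sigma^2$. Our goal is the following lemma.

\begin{lemma}[Core coupling]\label{lem:core}
Every centered $\sigma$-tame vector $w$ can be coupled with vectors $U^+,U^-$ so that $U^+-U^-=w$ and
\[
\dtv\big(U^\pm,\cN(0,v\,\Id)\big)\le2\sqrt n\,e^{-k/4},\qquad\text{where }v=(1+\sigma^2)(1+R^2).
\]
\end{lemma}

\paragraph{The Construction} Let $Z,Z_0,Z_1,Z_2,G$ be standard Gaussian vectors, independent of each other and of $w$. Put
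\[
\tilde w=w+\sqrt\lambda\,Z_0,\qquad Y=\tilde w+2\sigma Z_1,\qquad\Gamma=\Cov\tilde w .
\]
Then $\lambda\,\Id\preceq\Gamma\preceq2\sigma^2\Id$. Given symmetric tensors $a_j$ and $b_j$ of order $j$, define
\begin{equation}\label{eq:xi}
\Xi^\pm=Z\pm\tfrac12\tilde w+\sum_{j=2}^ka_j[H_{j-1}(Z)]+\sum_{j=3}^kb_j[H_{j-2}(Z)\otimes Y].
\end{equation}
For every choice of coefficients, $\Xi^+-\Xi^-=\tilde w$.

\paragraph{Two Tensor Norms} Let $T$ have order at least two. A \emph{split} is an ordered partition $(I,J)$ of its legs into nonempty sets. It turns $T$ into an operator $T_{J,I}:(\R^n)^{\otimes I}\to(\R^n)^{\otimes J}$. Write $\Gamma_I=\sum_{i\in I}\Gamma^{(i)}$, where $\Gamma^{(i)}$ acts as $\Gamma$ on leg $i$ and as the identity on the other legs. Define
\[
\nf T=\max_{(I,J)}\max\big\{\op{T_{J,I}},\ \op{\Gamma_J^{1/2}T_{J,I}\Gamma_I^{-1/2}}\big\},
\qquad
\ns T=\max_{(I,J)}\op{\Gamma_J^{-1/2}T_{J,I}\Gamma_I^{-1/2}} .
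\]
Both norms are invariant under permuting legs, so $\Sym$ does not increase them. For order at most $k$, we have $\nf T\le2k\sigma^2\ns T$. The main step of the construction is the choice of coefficients.

\begin{lemma}[Matching cumulants]\label{lem:match}
There are symmetric tensors with $\nf{a_j}\le\rho^j$ and $\nf{b_j}\le\rho^{j-2}$ for which both $\Xi^+$ and $\Xi^-$ have the same cumulants of orders $1,\dots,k$ as $\cN(0,\Id)$.
\end{lemma}

Two analytic lemmas turn this into a bound in total variation. They are proved in Appendix~\ref{app:analytic}.

\begin{lemma}[Regularity]\label{lem:regular}
Suppose $\nf{a_j}\le\rho^j$ and $\nf{b_j}\le\rho^{j-2}$ for all $j$. For either sign we can write $\Xi^\pm+\sigma Z_2=\Psi(V)$, where $V$ has Poincar\'e constant at most $1$ and $\Psi$ is a polynomial map with $\E\op{D\Psi(V)}^k\le2^k$.
\end{lemma}

\begin{lemma}[From moments to total variation]\label{lem:tv}
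Let $V$ have Poincar\'e constant at most $1$ and all moments finite. Let $\Psi$ be a polynomial map into $\R^n$ with $\E\op{D\Psi(V)}^k\le2^k$. Suppose $\Xi=\Psi(V)$ has the same moments up to order $k$ as $\cN(0,\Id)$. Then, for an independent standard Gaussian $G$,
\[
\dtv\big(\Xi+RG,\ \cN(0,(1+R^2)\Id)\big)\le\sqrt n\,e^{-k/4}.
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:core}]
Take the coefficients from Lemma~\ref{lem:match}. By Lemma~\ref{lem:regular}, the vectors $(\Xi^\pm+\sigma Z_2)/\sqrt{1+\sigma^2}$ satisfy the hypotheses of Lemma~\ref{lem:tv}. So the law of
\[
\tilde U^\pm=\Xi^\pm+\sigma Z_2+\sqrt{1+\sigma^2}\,RG
\]
is within $\sqrt n\,e^{-k/4}$ of $\cN(0,v\,\Id)$. Put $U^-=\tilde U^-$ and $U^+=\tilde U^+-\sqrt\lambda\,Z_0$. Then $U^+-U^-=w$. By Fact~\ref{fact:smooth}(b), $\dtv(U^+,\tilde U^+)\le\sqrt{n\lambda}\le\sqrt n\,e^{-k/4}$.
\end{proof}

\paragraph{Tools for Matching Cumulants} The proof of Lemma~\ref{lem:match} uses three claims, proved in Appendix~\ref{app:tensor}. Let $\kappa_r$ be the $r$-th cumulant tensor of $\tilde w$. The first claim bounds these tensors, and the second says that a tensor with small $\sharp$-norm can be divided by $\Gamma$.

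\begin{claim}[Cumulants of a tame vector]\label{cl:cumulants}
For $2\le r\le k$, we have $\ns{\kappa_r}\le\tau^{r-2}$ and $\nf{\kappa_r}\le\tau^r$.
\end{claim}

\begin{claim}[Division]\label{cl:division}
For $3\le r\le k$ there is a linear map $\mathsf D$ on symmetric tensors of order $r$ such that $(\mathsf DT)[\xi^{r-1}\otimes\Gamma\xi]=T[\xi^r]$ for all $\xi$, and $\nf{\mathsf DT}\le3k^2\ns T$.
\end{claim}

A \emph{network} is a finite family of tensors $T_u$ of order at least two, called vertices, in which some disjoint pairs of legs at distinct vertices are joined. Its value $T$ is the tensor on the remaining \emph{free} legs obtained by contracting the joined pairs.

Fix a split $(I,J)$ of the free legs and an ordering of the vertices. A leg is \emph{incoming} if it lies in $I$ or is joined to an earlier vertex, and \emph{outgoing} otherwise. The ordering is \emph{admissible} if every vertex has a leg of each kind.

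\begin{claim}[Networks]\label{cl:network}
\leavevmode
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item If the split $(I,J)$ has an admissible ordering, then $\op{T_{J,I}}\le\prod_u\nf{T_u}$.
\item Suppose the network is connected and has at least two free legs. Suppose also that each vertex without a free leg is joined to at least two distinct vertices that have one. Then $\nf T\le\prod_u\nf{T_u}$, and $\ns T\le\ns{T_{u_0}}\prod_{u\ne u_0}\nf{T_u}$ for every vertex $u_0$.
\end{enumerate}
\end{claim}

\begin{proof}[Proof of Lemma~\ref{lem:match}]
Let $\mathcal B$ be the compact convex set of tuples $(a_2,\dots,a_k,b_3,\dots,b_k)$ of symmetric tensors that obey the stated bounds. We regard the term $\pm\tilde w/2$ in \eqref{eq:xi} as a fixed coefficient $b_2=\pm\Id/2$, whose source is $\tilde w$ instead of $Y$. It also satisfies $\nf{b_2}\le\rho^0$.

\emph{The expansion.} Write $\Xi^\pm=Z+P^\pm(Z)$, suppressing the dependence on $\tilde w$ and $Y$. For polynomials $g$ we have $\E[e^{\langle\xi,Z\rangle}g(Z)]=e^{|\xi|^2/2}\,\E g(Z+\xi)$. So, as formal power series in $\xi$,
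\[
\log\E e^{\langle\xi,\Xi^\pm\rangle}=\frac{|\xi|^2}2+\sum_{m\ge1}\frac1{m!}\operatorname{cum}_m\big(\langle\xi,P^\pm(Z+\xi)\rangle\big),
\]
where $\operatorname{cum}_m$ is the $m$-th cumulant of a scalar variable. The tensor $H_j(Z+\xi)$ is the sum, over subsets of its legs, of a Hermite tensor of $Z$ on that subset and $\xi$ on each remaining leg. The term $m=1$ is therefore $\sum_ja_j[\xi^j]$.

For $m\ge2$ we apply Fact~\ref{fact:diagram}. Each term is a connected network with $m$ labeled \emph{main} vertices, each carrying some $a_j$ or $b_j$, and with one more vertex for each block of source legs. The free legs are those contracted with $\xi$, and every main vertex has at least one. A block of size $i$ carries $\kappa_i$, except that a block of two $Y$-legs carries $\Gamma+4\sigma^2\Id$, whose $\flat$-norm is at most $6\sigma^2\le\tau^2$. Each main vertex has at most one source leg, so Claim~\ref{cl:network}(b) applies.

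Let $R_r^\pm$ be the sum of the symmetrized values of these networks with $r$ free legs, each weighted by $1/m!$. The series has no linear term, and for $2\le r\le k$ its part of degree $r$, apart from $|\xi|^2/2$, is
\begin{equation}\label{eq:degree-r}
(a_r+R_r^\pm)[\xi^r].
\end{equation}

\emph{Counting and bounding networks.} Suppose a network has $r\le k$ free legs, $E$ matched pairs of Hermite legs and $m'$ source legs. Put $N=2E+m'$. Every main vertex has a free leg and a joined leg, so $2\le m\le\min\{r,N\}$. In particular, all blocks have size at most $k$.

For given $N$, there are at most $N^2$ choices of $(m,E)$ and at most $(2k)^m$ choices of main tensors. There are then at most $k^{4E}$ choices of matched pairs, and at most $k^{m'}$ partitions of the source legs. So the number of networks is at most $N^2(2k)^Nk^{2N}\le(8k^3)^N$.

The main vertices have $r+2E$ legs other than source legs, so the product of their $\flat$-norms is at most $\rho^{r+2E-m'}$. By Claim~\ref{cl:cumulants}, the blocks contribute at most $\tau^{m'}=\rho^{2m'}$. Hence the value $T$ of the network satisfies $\nf T\le\rho^{r+N}$, and
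\begin{equation}\label{eq:R}
\nf{R_r^\pm}\le\rho^r\sum_{N\ge2}(8k^3\rho)^N\le\rho^r .
\end{equation}
If the network contains a copy of $b_2$, then the block joined to that copy carries some $\kappa_i$. Taking this block as $u_0$ in Claim~\ref{cl:network}(b) gives
\begin{equation}\label{eq:sharp}
\ns T\le\tau^{-2}\rho^{r+N}=\rho^{r+N-4}.
\end{equation}

\emph{The difference between the signs.} Only networks containing $b_2$ depend on the sign, and they have $m'\ge2$. Those with $N=2$ thus have $E=0$ and $m=m'=2$. All networks of this last kind together contribute
\[
\tfrac12\Var\Big(\pm\tfrac12\langle\xi,\tilde w\rangle+\sum_{j\ge3}b_j[\xi^{j-1}\otimes Y]\Big).
\]
The difference of this expression for the two signs is $\sum_{j\ge3}b_j[\xi^{j-1}\otimes\Gamma\xi]$. So for $3\le r\le k$,
\begin{equation}\label{eq:diff}
(R_r^+-R_r^-)[\xi^r]=b_r[\xi^{r-1}\otimes\Gamma\xi]+D_r[\xi^r],
\end{equation}
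where the symmetric tensor $D_r$ collects the networks that contain $b_2$ and have $N\ge3$. By \eqref{eq:sharp},
\begin{equation}\label{eq:D}
\ns{D_r}\le2\rho^{r-4}\sum_{N\ge3}(8k^3\rho)^N\le2048\,k^{-3}\rho^{r-2}.
\end{equation}
When $r=2$, a network has exactly two main vertices, each with one free leg. If one of them is $b_2$, then $E=0$, so the other is also $b_2$. Hence $R_2^+=R_2^-$.

\emph{The fixed point.} Consider the polynomial map on $\mathcal B$ given by $a_r\mapsto-R_r^+$ and $b_r\mapsto-\mathsf DD_r$. By \eqref{eq:R}, \eqref{eq:D} and Claim~\ref{cl:division}, it maps $\mathcal B$ into itself once $k\ge6144$. Brouwer's theorem gives a fixed point. At this point \eqref{eq:degree-r} vanishes for the sign $+$. The right side of \eqref{eq:diff} vanishes too, so \eqref{eq:degree-r} also vanishes for the sign $-$.
\end{proof}

\section{Proofs of Theorems \ref{thm:sets}, \ref{thm:coupling} and \ref{thm:robust}}

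We begin with the coupling theorem, from which the other two follow.

\begin{proof}[Proof of Theorem~\ref{thm:coupling}]
Choose $k=O(\log(n/\delta))$ as in Section~\ref{sec:core}, large enough that $8k\sqrt n\,e^{-k/4}\le\delta/2$. Decompose $X$ by Lemma~\ref{lem:increments} and put $t=\sigma/\sqrt{8k}$. On each atom of $\cF_{i-1}$ the vector $tw_i$ is centered and $\sigma$-tame, so Lemma~\ref{lem:core} provides a coupling for it. Draw $(U_i^+,U_i^-)$ from that coupling conditioned on the value of $tw_i$, using fresh randomness for each $i$. Then $U_i^+-U_i^-=tw_i$.

The pairs with index less than $i$ depend only on $\cF_{i-1}$ and their own randomness. Conditionally on them and on $\cF_{i-1}$, the law of $U_i^\pm$ is therefore within $2\sqrt n\,e^{-k/4}$ of $\cN(0,v\,\Id)$. Replacing the terms one at a time shows that, for either sign, $\sum_iU_i^\pm$ is within $2k\sqrt n\,e^{-k/4}$ of $\cN(0,kv\,\Id)$. With a new independent standard Gaussian $G$, set
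\[
U^+=G+\sum_iU_i^++tX_{\mathrm{rem}},\qquad U^-=G+\sum_iU_i^- .
\]
Then $U^+-U^-=tX$. By Fact~\ref{fact:smooth}(b) and the bound on $X_{\mathrm{rem}}$, each of $U^\pm$ is within $8k\sqrt n\,e^{-k/4}\le\delta/2$ of $\cN(0,(kv+1)\Id)$.

Maximal couplings now give standard Gaussian vectors $G_1,G_2$ such that, with probability at least $1-\delta$, both $U^+=\sqrt{kv+1}\,G_1$ and $U^-=-\sqrt{kv+1}\,G_2$. On that event $X=L_0(G_1+G_2)$, where $L_0=\sqrt{kv+1}/t=O(k^{30.5})$. For any $L\ge L_0$, apply this to the $1$-subgaussian vector $(L_0/L)X$.
\end{proof}

The passage to sets is a Hahn--Banach argument, as in Talagrand's deduction of the three-summand result in \cite{HST26}.

\begin{proof}[Proof of Theorem~\ref{thm:sets}]
Choose compact sets $A'\subset A$ and $B'\subset B$, consisting of Lebesgue density points of $A$ and $B$, with $\gamma_n(A')+\gamma_n(B')\ge1+3\eps/4$. Then $A'+B'$ lies in the interior of $A+B$. Indeed, if $a\in A'$, $b\in B'$ and $x$ is close to $a+b$, then $A$ and $x-B$ each fill more than half of a small ball around $a$.

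Let $L_0$ be the dilation from Theorem~\ref{thm:coupling} for $\delta=\eps/4$. Take a continuous $f_0:\R^n\to[0,1]$ that equals $0$ on $L_0(A'+B')$ and $1$ outside $L_0(A+B)$. For every $1$-subgaussian $X$, a union bound over the events $G_1\notin A'$, $G_2\notin B'$ and $X\ne L_0(G_1+G_2)$ gives
\begin{equation}\label{eq:f0}
\E f_0(X)\le1-\eps/2 .
\end{equation}

On bounded continuous functions, define the sublinear functional
\[
p(f)=\inf\Big\{\int\psi\,d\gamma_n:\ \psi:\R^n\to\R\text{ is convex and }\psi\ge f\Big\}.
\]
By the Hahn--Banach theorem there is a linear $\Lambda\le p$ with $\Lambda(f_0)=p(f_0)$. Since $\Lambda(f)\le\sup f$, it is positive and $\Lambda(1)=1$. It is tight, because $\Lambda(\min\{1,|x|^2/t^2\})\le n/t^2$. So it is integration against a probability measure. This measure is $1$-subgaussian, because $\Lambda(\min\{t,e^{\langle u,x\rangle}\})\le e^{|u|^2/2}$ for all $t$ and $u$. By \eqref{eq:f0}, $p(f_0)\le1-\eps/2$.

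Thus some convex $\psi\ge f_0\ge0$ has $\int\psi\,d\gamma_n\le1-\eps/4$. The open convex set $K_0=\{\psi<1\}$ is contained in $L_0(A+B)$, and $\psi(0)\le1-\eps/4$ by Jensen's inequality. Let $M=16/(\eps\alpha)$. If $\psi(x)<M\eps/4$, then
\[
\psi(x/M)\le(1-1/M)(1-\eps/4)+\psi(x)/M<1 .
\]
Markov's inequality gives $\gamma_n(MK_0)\ge1-\alpha/4$. So $MK_0\cap(-MK_0)$ is an open symmetric convex subset of $ML_0(A+B)$ with measure at least $1-\alpha/2$. It contains a compact symmetric convex body of measure at least $1-\alpha$. The claim about $L_n$ follows by taking $A=B$ and using Fact~\ref{fact:known}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:robust}]
Suppose $(X,Y)$ witnesses $\theta\in\mathcal M_\eta$, and put $\Delta=(Y-X)/2$. Then $\E\Delta=\theta/2$, and $\Sigma^{-1/2}(\Delta-\E\Delta)$ is an average of two standard Gaussian vectors. So $\theta/2\in\mathcal S_\eta$.

Conversely, suppose $\Delta$ witnesses $\theta\in\mathcal S_\eta$. Apply Theorem~\ref{thm:coupling} to $\Sigma^{-1/2}(\Delta-\theta)$ with $\delta=\eta$. Put $Y=\theta/L+\Sigma^{1/2}G_1$ and $X=-\Sigma^{1/2}G_2$. With probability at least $1-\eta$ we have $Y-X=\Delta/L$. Hence $\Pr[X_i\ne Y_i]\le2\eta$ for all $i$, and $\theta/L\in\mathcal M_{2\eta}$.
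\end{proof}

\appendix
\section*{Appendix}

Appendix~\ref{app:intro} proves Fact~\ref{fact:known} and discusses related work and open problems. Appendix~\ref{app:core} contains the proofs deferred from Section~\ref{sec:core}.

\section{Omitted Details from Section~\ref{sec:intro}}\label{app:intro}

\subsection{Discussion on Fact~\ref{fact:known}}\label{app:known}

We claim no novelty for either bound. The upper bound is the Steinhaus argument noted in \cite{Son26}. If $|x|\le1/2$, then $\dtv(\cN(0,\Id),\cN(x,\Id))<1/3$. So $\gamma_n(x-A)>1/3$, and $x-A$ meets $A$. Hence $4\sqrt n\,(A+A)$ contains the ball of radius $2\sqrt n$, whose measure is at least $3/4$.

The lower bound is a quantitative version of the known obstructions \cite{Tal95,LSS22}. Let $t=\pi\sqrt{2/\log n}$ and $A=\{x:\sum_i\cos(\pi x_i/t)>0\}$. Under $\gamma_n$ the sum has mean $n^{3/4}$ and variance at most $n$, so $\gamma_n(A)\ge1-n^{-1/2}\ge2/3$. If $x+y\in\{\pm t\}^n$, then the sums for $x$ and $y$ are negatives of each other. Thus $L(A+A)$ misses $\{\pm Lt\}^n$. By Banaszczyk's theorem \cite{Ban98}, every convex body of measure at least $1/2$ contains a signed sum of any given vectors of norm at most $1/5$. Applied to the vectors $Lte_i$, this gives $L_n\ge1/(5t)$.

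\subsection{Related Work}\label{app:related}

\paragraph{Comparison with \cite{Son26,HST26}} Song \cite{Son26} proved that a centered contraction of a Gaussian vector is an average of two standard Gaussians. The proof in \cite{HST26} couples $X$ with a Gaussian $G$ so that $G-X$ is conditionally uniformly log-concave. Then $G-X$ is a sum of two Gaussians, and $G$ is the third summand. That result is exact and dimension-free, which is impossible with two summands. Our proof of Theorem~\ref{thm:coupling} uses neither convex order nor the majorizing measure theorem.

\paragraph{Other Variants of the Convexity Problem} Johnston \cite{Joh25} showed that convex combinations of boundedly many points do not suffice. Ercan \cite{Erc26} treats three summands without dilation, and Mazhar \cite{Maz26} gives a constructive version with more summands. Liu, Sah and Sawhney \cite{LSS22} coupled two real Gaussians so that their sum takes three values.

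\paragraph{Measure Decompositions} Low-information decompositions into well-behaved components appear in the work of Austin \cite{Aus20} and Eldan \cite{Eld20}. Optimizing a difference of entropies over mixtures is the concave envelope method of information theory \cite{Nai13}. In quantum language, the vectors $\phi(x)$ are coherent states and $S(\mu)$ is a Holevo information \cite{Hol73}. Inequality \eqref{eq:cs} rests on a standard comparison of quantum Fisher informations \cite{Pet96}.

\paragraph{Cumulants and Networks} Adjusting cumulants by polynomial perturbations of a Gaussian goes back to the Cornish--Fisher expansion, and Davie \cite{Dav14} used it to build multivariate couplings. Lemma~\ref{lem:tv} adapts Fathi's principle \cite{Fat18} that a Poincar\'e inequality and matching moments give fast Gaussian approximation after smoothing. Polynomials of Appell type are used with Poincar\'e inequalities in \cite{LL22,BK26}. Bounding a network by ordering its vertices follows Mingo and Speicher \cite{MS12}, and bounding matrix chaos by flattenings goes back to Haagerup and Pisier \cite{HP93}.

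\subsection{Open Problems}

The exact order of $L_n$ remains open between $\sqrt{\log n}$ and $\log^{31}n$. Our proof is also not algorithmic, and it would be interesting to sample the coupling of Theorem~\ref{thm:coupling} efficiently. Finally, Theorem~\ref{thm:robust} uses only the support of $\Delta$. The dependence on $n$ in that theorem may therefore be removable, although it is necessary in Theorem~\ref{thm:coupling}.

\section{Omitted Details from Section~\ref{sec:core}}\label{app:core}

\subsection{Tensor Estimates}\label{app:tensor}

\begin{proof}[Proof of Claim~\ref{cl:cumulants}]
The $\flat$-bound follows from the $\sharp$-bound, because $2k\sigma^2\le\tau^2$. Since $\kappa_2=\Gamma$ has $\sharp$-norm $1$, we may assume $r\ge3$. Then $\kappa_r$ is also the cumulant tensor of $w$.

Let $\Lambda(\xi)=\log\E e^{\langle\xi,w\rangle}$, and define the Appell tensors by $\sum_pP_p(x)[\xi^p]/p!=e^{\langle\xi,x\rangle-\Lambda(\xi)}$. For a symmetric $T$ of order $p\ge1$, the polynomial $F_T=\langle T,P_p\rangle$ has degree at most $p$. It satisfies $\E F_T(w)=0$ and $\partial_iF_T=pF_{T[e_i]}$. Put $\vartheta=2k\sigma$. We show by induction on $p\le k$ that
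\begin{equation}\label{eq:appell}
\E F_T(w)^2\le\vartheta^{2(p-1)}\,\|(\Gamma^{(1)})^{1/2}T\|^2 .
\end{equation}
For $p=1$ this is $\Cov w\preceq\Gamma$. For $p\ge2$ and $1\le j\le p-1$, the entries of $\nabla^jF_T$ are Appell polynomials of order $p-j\ge1$, multiplied by a factor of at most $k^j$. Tameness and the induction hypothesis give
\[
\E F_T(w)^2\le\sum_{j=1}^{p-1}\frac{(k\sigma)^{2j}}{j!}\,\vartheta^{2(p-j-1)}\,\|(\Gamma^{(1)})^{1/2}T\|^2 .
\]
Since $\sum_{j\ge1}4^{-j}/j!\le1$, this proves \eqref{eq:appell}.

For a general $T$ with set of legs $I$, we have $\langle T,P_p\rangle=F_{\Sym T}$. The map $\Sym$ is an orthogonal projection that commutes with $\Gamma_I$. So $\|(\Gamma^{(1)})^{1/2}\Sym T\|$ is at most $\|\Gamma_I^{1/2}T\|$, and it is also at most $\vartheta\|T\|$. For disjoint nonempty $I,J$ with $|I|+|J|\le k$, let $M_{J,I}=\E[P_{|J|}(w)\otimes P_{|I|}(w)]$, viewed as an operator. By Cauchy--Schwarz and \eqref{eq:appell},
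\begin{equation}\label{eq:M}
\op{\Gamma_J^{-1/2}M_{J,I}\Gamma_I^{-1/2}}\le\vartheta^{|I|+|J|-2},\qquad\op{M_{J,I}}\le\vartheta^{|I|+|J|}.
\end{equation}

The generating function of the tensors $\E[P_p(w)\otimes P_q(w)]$ is $\exp(\Lambda(\xi+\zeta)-\Lambda(\xi)-\Lambda(\zeta))$. Those with exactly one of $p,q$ equal to zero vanish. Taking logarithms gives, for any split $(I,J)$ of $r$ legs,
\[
(\kappa_r)_{J,I}=\sum_\pi(-1)^{|\pi|-1}(|\pi|-1)!\bigotimes_{B\in\pi}M_{B\cap J,\,B\cap I}.
\]
Here $\pi$ ranges over the partitions of the legs in which every block meets both $I$ and $J$. In each term, apply the first bound of \eqref{eq:M} to one block $B$ and the second bound to the other blocks. This is legitimate because $\Gamma_I\succeq\Gamma_{B\cap I}$ and $\Gamma_J\succeq\Gamma_{B\cap J}$. Finally, $\sum_\pi(|\pi|-1)!\le r^r\le k^{3(r-2)}$. Hence $\ns{\kappa_r}\le(k^3\vartheta)^{r-2}\le\tau^{r-2}$.
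\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:division}]
Let $\Gamma_{[r]}$ be the sum of $\Gamma^{(i)}$ over all legs, and set $b=\mathsf DT=r\,\Gamma_{[r]}^{-1}T$. This tensor is symmetric, so
\[
b[\xi^{r-1}\otimes\Gamma\xi]=\tfrac1r(\Gamma_{[r]}b)[\xi^r]=T[\xi^r].
\]
Fix a split and put $T'=\Gamma_J^{-1/2}T_{J,I}\Gamma_I^{-1/2}$, so that $\op{T'}\le\ns T$. Since $\Gamma_{[r]}=\Gamma_I+\Gamma_J$,
\[
b_{J,I}=r\int_0^\infty\Gamma_J^{1/2}e^{-t\Gamma_J}\,T'\,\Gamma_I^{1/2}e^{-t\Gamma_I}\,dt,
\qquad
\Gamma_J^{1/2}b_{J,I}\Gamma_I^{-1/2}=r\int_0^\infty\Gamma_Je^{-t\Gamma_J}\,T'\,e^{-t\Gamma_I}\,dt .
\]
The spectra of $\Gamma_I$ and $\Gamma_J$ lie in $[\lambda,1]$. For $x$ in this interval,
\[
\sqrt x\,e^{-tx}\le\min\{1,t^{-1/2}\}\,e^{-\lambda t/2},\qquad xe^{-tx}\le\min\{1,t^{-1}\},\qquad e^{-tx}\le e^{-\lambda t}.
\]
So both integrands have operator norm at most $\min\{1,t^{-1}\}e^{-\lambda t}\ns T$. The claim follows from $\int_0^\infty\min\{1,t^{-1}\}e^{-\lambda t}\,dt\le2+\log(1/\lambda)\le3k$.
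\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:network}]
Fix a split and an admissible ordering $1,\dots,h$ of the vertices. Let $W_i$ be the set of wires that cross the gap after vertex $i$. These are the $I$-legs of later vertices, the $J$-legs of vertices up to $i$, and the joined pairs with one end on each side. Then $W_0=I$, $W_h=J$ and $T_{J,I}=X_h\cdots X_1$. Here $X_i$ is the flattening of $T_i$ from its incoming legs to its outgoing legs, tensored with the identity on the set $S$ of wires that pass it. Since $\op{X_i}\le\nf{T_i}$, part (a) follows.

Write $\mathrm{in}$ and $\mathrm{out}$ for the two sets of legs of vertex $i$. The operator $\Gamma_S$ commutes with $X_i$. So for every $x$,
\[
\|\Gamma_{W_i}^{1/2}X_ix\|^2=\|\Gamma_{\mathrm{out}}^{1/2}X_ix\|^2+\|X_i\Gamma_S^{1/2}x\|^2
\le\nf{T_i}^2\big(\|\Gamma_{\mathrm{in}}^{1/2}x\|^2+\|\Gamma_S^{1/2}x\|^2\big)=\nf{T_i}^2\,\|\Gamma_{W_{i-1}}^{1/2}x\|^2 .
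\]
The same argument applies to the transpose of $X_i$. Also $\Gamma_{W_i}\succeq\Gamma_{\mathrm{out}}$ and $\Gamma_{W_{i-1}}\succeq\Gamma_{\mathrm{in}}$. We therefore have three bounds:
\begin{gather*}
\op{\Gamma_{W_i}^{1/2}X_i\Gamma_{W_{i-1}}^{-1/2}}\le\nf{T_i},\qquad
\op{\Gamma_{W_i}^{-1/2}X_i\Gamma_{W_{i-1}}^{1/2}}\le\nf{T_i},\\
\op{\Gamma_{W_i}^{-1/2}X_i\Gamma_{W_{i-1}}^{-1/2}}\le\ns{T_i}.
\end{gather*}
Multiplying the first bound over all $i$ controls $\Gamma_J^{1/2}T_{J,I}\Gamma_I^{-1/2}$. To control $\Gamma_J^{-1/2}T_{J,I}\Gamma_I^{-1/2}$, use the first bound before $u_0$, the third at $u_0$, and the second after $u_0$. In both cases the intermediate weights cancel.

It remains to show that, under the hypotheses of (b), every split has an admissible ordering. Add to the graph of the network two adjacent vertices $s$ and $t$. Join $s$ to each vertex with a leg in $I$, and $t$ to each vertex with a leg in $J$. Deleting $s$ or $t$ leaves a connected graph, because the network is connected and $I,J$ are nonempty. Now delete any other vertex. Every remaining vertex with a free leg is adjacent to $s$ or $t$, and every remaining vertex without one still has a neighbor with a free leg. So the graph is $2$-connected, and the ordering from Fact~\ref{fact:st} is admissible.
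\end{proof}

\subsection{Analytic Estimates}\label{app:analytic}

\begin{proof}[Proof of Lemma~\ref{lem:regular}]
Let $Y'=\tilde w\pm2\sigma Z_2$ and $V=(Z,Y,Y')$. Then $\Xi^\pm+\sigma Z_2=\Psi(V)$, where
\[
\Psi(z,y,y')=z\pm\tfrac12y'+\sum_{j=2}^ka_j[H_{j-1}(z)]+\sum_{j=3}^kb_j[H_{j-2}(z)\otimes y].
\]

\emph{The Poincar\'e constant.} We first show that $w+tG$ has constant at most $2t^2$ for $t\ge\sigma$. Let $g$ be a polynomial and $F(x)=\E g(x+tG)$. Tameness and Fact~\ref{fact:smooth}(a) give $\Var F(w)\le\E\Var(g(w+tG)\mid w)$. By the Gaussian Poincar\'e inequality,
\[
\Var g(w+tG)\le2\,\E\Var(g(w+tG)\mid w)\le2t^2\,\E|\nabla g(w+tG)|^2 .
\]
The law of $w+tG$ is bounded by a multiple of a Gaussian measure, and polynomials are dense in the Sobolev space $W^{1,2}$ of that measure. So the inequality extends to all test functions.

Apply the rotation $(y,y')\mapsto(y+y',y-y')/\sqrt2$ to the pair $(w+2\sigma Z_1,\,w\pm2\sigma Z_2)$. The result has two independent components, distributed as $\sqrt2\,(w+\sqrt2\sigma G)$ and $2\sigma G$. So the pair has constant at most $8\sigma^2$. Adding $\sqrt\lambda\,(Z_0,Z_0)$ shows that $(Y,Y')$ has constant at most $8\sigma^2+2\lambda\le1$. Since $Z$ is independent of $(Y,Y')$, the vector $V$ has constant at most $1$.

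\emph{The Jacobian.} Differentiating $\Psi$ gives
\[
\op{D\Psi(V)}\le\frac32+k\sum_{j=2}^k\op{a_j[H_{j-2}(Z)]}+\sum_{j=3}^k\Big(k\op{b_j[H_{j-3}(Z)\otimes Y]}+\op{b_j[H_{j-2}(Z)]}\Big).
\]
Each matrix $M$ on the right is symmetric, and is obtained by contracting $j-2$ legs of a tensor $T\in\{a_j,b_j\}$. Apply Fact~\ref{fact:diagram} to the entries of $M^k$. This writes $\E M^k$ as a sum of networks, each containing a path of $k$ copies of $T$ with one free leg at each end.

With $i\le k$ Hermite legs per copy, there are at most $(ik)^{ik/2}\le k^{ik}$ matchings. If there are source legs, they have at most $k^k$ partitions. So there are at most $k^{(j-2)k}$ networks. Order the copies of $T$ along the path, and insert each block directly after its first neighbor. This ordering is admissible. Every block has size at most $k$, and so has $\flat$-norm at most $1$. Claim~\ref{cl:network}(a) now gives
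\[
\E\op M^k\le\tr\E M^k\le n\big(k^{j-2}\nf T\big)^k\le\big(e\,k^{j-2}\nf T\big)^k .
\]
Hence the $L^k$ norm of $\op{D\Psi(V)}$ is at most $\frac32+e\sum_{j\ge2}k^{j-1}\rho^j+2e\sum_{j\ge3}k^{j-1}\rho^{j-2}\le2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tv}]
We first record an $L^p$ form of the Poincar\'e inequality. Let $F$ be a smooth tensor-valued function, with $F$ and $\nabla F$ of polynomial growth and $\E F(V)=0$. Let $2\le p\le4$, and evaluate all norms at $V$. The Poincar\'e inequality for $\|F\|^{p/2}$ and H\"older's inequality give $\Var\|F\|^{p/2}\le4\|F\|_p^{p-2}\|\nabla F\|_p^2$. Also $(\E\|F\|^{p/2})^2\le\|F\|_2^p\le\|F\|_p^{p-2}\|\nabla F\|_2^2$. Adding the two bounds,
\begin{equation}\label{eq:Lp}
\|F\|_p\le\sqrt5\,\|\nabla F\|_p .
\end{equation}

Let $|f_0|\le1$ be measurable and put $f(x)=\E f_0(x+RG)$. By Fact~\ref{fact:smooth}(a), $\|\nabla^jf(x)\|\le\sqrt{j!}/R^j$ for all $x$. With $(T_t)$ the Ornstein--Uhlenbeck semigroup, the vector field $g=\int_0^\infty e^{-t}\,T_t\nabla f\,dt$ solves Stein's equation
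\[
\langle x,g(x)\rangle-\dv g(x)=f(x)-\int f\,d\gamma_n .
\]
It satisfies $\|\nabla^jg(x)\|\le\sqrt{(j+1)!}/R^{j+1}$. For $\ell=k/4$, this gives $\|\nabla^\ell g(x)\|\le15^{-\ell}$.

Choose a polynomial vector field $q$ of degree at most $\ell-1$ so that $h=g-q$ satisfies $\E\nabla^jh(\Xi)=0$ for $0\le j<\ell$. Its coefficients can be determined successively, from the top degree down. Define $p_j\in[2,4]$ by $1/p_j=1/2-j/k$ for $0\le j\le\ell$. Apply \eqref{eq:Lp} to $F=(\nabla^jh)\circ\Psi$. The chain rule and H\"older's inequality give, for $j<\ell$,
\[
\|\nabla^jh(\Xi)\|_{p_j}\le\sqrt5\,\big(\E\op{D\Psi(V)}^k\big)^{1/k}\,\|\nabla^{j+1}h(\Xi)\|_{p_{j+1}}\le5\,\|\nabla^{j+1}h(\Xi)\|_{p_{j+1}} .
\]
Since $\nabla^\ell h=\nabla^\ell g$, both $\|h(\Xi)\|_2$ and $\|\nabla h(\Xi)\|_2$ are at most $5^\ell15^{-\ell}=3^{-\ell}$.

The polynomial $\langle x,q\rangle-\dv q$ has degree at most $\ell$ and Gaussian mean zero. By moment matching, it has mean zero at $\Xi$ as well. Using $\E|\Xi|^2=n$ and $|\dv h|\le\sqrt n\,\|\nabla h\|$, we conclude that
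\[
\Big|\E f(\Xi)-\int f\,d\gamma_n\Big|=\big|\E[\langle\Xi,h(\Xi)\rangle-\dv h(\Xi)]\big|\le2\sqrt n\,3^{-\ell}.
\]
The total variation distance in the lemma is half the supremum of the left side over $f_0$. It is therefore at most $\sqrt n\,3^{-k/4}\le\sqrt n\,e^{-k/4}$.
\end{proof}

\end{document}
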